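\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Proposition}[Theorem]{Proposition}
\theoremstyle{definition}
\newtheorem*{Definition}{Definition}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\F}{\mathbb F}
\newcommand{\cE}{\mathcal E}
\newcommand{\cH}{\mathcal H}
\newcommand{\cN}{\mathcal N}
\newcommand{\cO}{\mathcal O}
\newcommand{\cR}{\mathcal R}
\newcommand{\cT}{\mathcal T}
\newcommand{\cV}{\mathcal V}
\newcommand{\B}{\mathbf B}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ker}{Ker}
\DeclareMathOperator{\Nrd}{Nrd}
\DeclareMathOperator{\Spa}{Spa}
\DeclareMathOperator{\Spd}{Spd}
\DeclareMathOperator{\diag}{diag}
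\DeclareMathOperator{\inv}{inv}

\begin{document}

\title[The Schur multiplier of the norm one group]
{The Schur multiplier of the norm one group of a $p$-adic division algebra}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $D$ be a central division algebra of degree at least $2$ over a finite extension $F$ of $\Q_p$, and let $n$ be the number of roots of unity of $p$-power order in $F$. Prasad and Raghunathan bounded the order of $H^2(SL_1(D),\R/\Z)$ from below by $n$, and Ershov bounded it from above for $p\geq 5$. We determine this group for all $p$, $F$ and $D$. It is cyclic of order $n$, except for the quaternion algebras over $\Q_3$ and $\Q_2$, where it is $\Z/3$ and $\Z/4\oplus\Z/2$, respectively. The proof uses equivariant families of vector bundles on the Fargues--Fontaine curve.
\end{abstract}

\maketitle

\section{Introduction}

Let $F$ be a finite extension of $\Q_p$, and let $G$ be the group of $F$-points of a simply connected, absolutely almost simple algebraic group. The topological central extensions of $G$ are governed by the continuous cohomology group $H^2(G,\R/\Z)$. For isotropic groups it is dual to the group of roots of unity in $F$. This is due to Moore \cite{Mo} and Matsumoto \cite{Ma} in the split case, to Deodhar \cite{De} and Deligne in the quasi-split case, and to Prasad--Raghunathan \cite{PR1} and Prasad--Rapinchuk \cite{PRp} in general.

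The anisotropic groups are the norm one groups $SL_1(D)$ of central division algebras $D$ over $F$ of degree $d\geq2$. Let $p^m$ be the number of roots of unity of $p$-power order in $F$. Leaving aside the quaternion algebras over $\Q_2$ and $\Q_3$, Prasad and Raghunathan \cite{PR2} showed that $H^2(SL_1(D),\R/\Z)$ is cyclic of order $p^N$ with $N\geq m$, and that $N=0$ if $m=0$. The best upper bounds known to us are those of Ershov \cite{Er}. They involve the exponent $w$ of $p$ in the ramification index of $F$. He proved that $N\leq w+6$ for $p\geq5$, and that $N\leq w+1$ if $p\geq 4w+15$ or under certain hypotheses on $F$ and $d$. He deduced that $N=m$ when $F$ is cyclotomic, $p\geq19$ and $d$ is not a power of $p$.

In this paper we show that the lower bound of \cite{PR2} is the exact answer, and we also treat the two remaining algebras.

\begin{Theorem}\label{main}
Let $p$ be any prime, let $F$ be a finite extension of $\Q_p$ containing exactly $p^m$ roots of unity of $p$-power order, and let $D$ be a central division algebra over $F$ of degree $d\geq 2$.
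\begin{itemize}
\item[(a)] If $D$ is not the quaternion algebra over $\Q_2$ or $\Q_3$, then
$$H^2(SL_1(D),\R/\Z)\cong\Z/p^m.$$
\item[(b)] If $F=\Q_3$ and $d=2$, then $H^2(SL_1(D),\R/\Z)\cong\Z/3$.
\item[(c)] If $F=\Q_2$ and $d=2$, then $H^2(SL_1(D),\R/\Z)\cong\Z/4\oplus\Z/2$.
\end{itemize}
\end{Theorem}

One always has $m\leq w+1$, so part (a) contains all four parts of \cite[Theorem~1.1]{Er}. It also shows that, apart from two groups, the $p$-primary part of $H^2(G,\R/\Z)$ is given by the same formula in the isotropic and anisotropic cases. Part (a) is the main result. Parts (b) and (c) are finite computations, included for completeness. They concern subgroups of the Morava stabilizer groups of height two, whose cohomology has been studied in detail \cite{He,Be}, and we make no claim of priority for them.

\medskip
Here is an outline of the proof of (a). Put $G=SL_1(D)$ and $n=p^m>1$. By \cite{PR2}, the Schur multiplier $\Pi$ of $G$, that is, the dual of $H^2(G,\R/\Z)$, is a cyclic $p$-group. It therefore suffices to find a generator of $\Pi$ killed by $n$. For $SL_3(F)$ one would take the class defined by the commuting elements $\diag(\zeta,\zeta^{-1},1)$ and $\diag(u,1,u^{-1})$, where $\zeta$ has order $n$ and $u$ is a suitable uniformizer. There is no such pair in $D$ when $p\nmid d$, since all elements of $p$-power order are then central.

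Instead we write $D=\End(\cE)$ for a stable vector bundle $\cE$ on the Fargues--Fontaine curve, and let the two elements act on a \emph{family} of bundles isomorphic to $\cE$. The family consists of the nonsplit extensions of $\cE_2$ by $\cE_1$, where $\cE_1$ and $\cE_2$ are suitable stable bundles of smaller rank. The first element acts by $\zeta$ on $\cE_1$ and trivially on $\cE_2$. The base of the family is Drinfeld's upper half plane modulo translations, and it has no mod $p$ cohomology in degrees $1$ and $2$. For this reason the pair still defines a class in $\Pi$, up to an ambiguity that we control, and this class is killed by $n$. To see that it is a generator, we evaluate the second Chern class on it. The Whitney formula allows us to replace the family by $\cE_1\oplus\cE_2$, and the result is the Hilbert symbol $(\zeta,u)$. When $n=2$ and $d$ is even we need a second, simpler family, which comes from a maximal subfield of $D$.

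Several ingredients come from earlier work. Central extensions were obtained from degree four \'etale characteristic classes by Deligne \cite{Dl}, and Zhao \cite{Zh} carried this construction over to bundles on the Fargues--Fontaine curve; see also \cite{SZ}. Moduli spaces of such bundles are used to study the cohomology of $D^*$ in \cite{BSSW} and \cite{BMR}. The latter paper considers the extensions $0\to\cO\to\cO(1/h)\to\cO(1/(h-1))\to0$ for $F=\Q_p$, presents their moduli space as a quotient of the upper half plane, and proves that it is a homology sphere for the cohomology of the structure sheaf. Our first family generalizes this one to arbitrary $F$ and slope, and Lemma~\ref{acyclic} is a low degree analogue of that computation. What we add is the use of such families, together with $c_2$, to produce a generator of $\Pi$ of known order.

\medskip\noindent
{\bf Organization.} Section~2 recalls what we need about $SL_1(D)$, and \S~3 does the same for the curve. In \S~4 we relate Chern classes to Hilbert symbols. In \S~5 we deduce Theorem~\ref{main}(a) from the existence of certain families, which are constructed in \S~6. Parts (b) and (c) are proved in \S~7.

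\medskip\noindent
{\bf Restrictions on $p$.} There are none. In \S\S~4--6 we assume that $m\geq1$ and that $D$ is not the quaternion algebra over $\Q_2$.

\medskip\noindent
{\bf Basic notations.} We keep the notation $F,D,d,m$, and put $G=SL_1(D)$, $n=p^m$ and $\Lambda=\Z/n$. The residue field of $F$ is $\F_q$, and $\zeta\in F$ is a root of unity of order $n$. The reduced norm is denoted by $\Nrd$. Cohomology of topological groups is continuous, and commutator subgroups of profinite groups are closed.

\section{Central extensions of $SL_1(D)$}

Let $\pi$ be a uniformizer of $D$, and put $G_j=G\cap(1+\pi^jO_D)$ for $j\geq1$. We use the following facts from \cite{Ri}, which are reviewed in \cite[\S~4]{Er}. The residue field of $D$ is $\F_{q^d}$, and $\pi$ acts on it by a generator $\sigma$ of the Galois group over $\F_q$. One has $G=G_1\rtimes\Delta$, where $G_1$ is pro-$p$ and $\Delta$ is isomorphic to the norm one subgroup of $\F_{q^d}^*$. The map $1+c\pi^j\mapsto \bar c$ identifies $G_j/G_{j+1}$ with $\F_{q^d}$ if $d\nmid j$, and with the elements of trace zero if $d\mid j$. Finally, $H^2(G,\R/\Z)\cong H^2(G,\Q_p/\Z_p)$ by \cite[2.0, 2.1]{PR2}.

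\begin{Lemma}\label{H1}
$H^1(G,\Q_p/\Z_p)=0$.
\end{Lemma}

\begin{proof}
It is enough to check that $G_j\subseteq[G,G]G_{j+1}$ for all $j\geq1$. A generator $t$ of $\Delta$ lies in no proper subfield of $\F_{q^d}$. If $d\nmid j$, it acts on $G_j/G_{j+1}$ as multiplication by $t/\sigma^j(t)\neq1$, which proves the claim. If $d\mid j$, the commutators of $G_1$ with $G_{j-1}$ give all elements $c-\sigma^{-1}(c)$, hence all elements of trace zero.
\end{proof}

The next theorem is the main result of \cite{PR2}; see also \cite[\S~1]{Er}.

\begin{Theorem}[Prasad--Raghunathan]\label{PR}
If $D$ is not the quaternion algebra over $\Q_2$, then $H^2(G,\Q_p/\Z_p)$ is a finite cyclic group. It is trivial if $m=0$ and $D$ is not the quaternion algebra over $\Q_3$.
\end{Theorem}

This settles Theorem~\ref{main}(a) for $m=0$. For the rest of this section we exclude the quaternion algebra over $\Q_2$. Let $\Pi$ be the Pontryagin dual of $H^2(G,\Q_p/\Z_p)$, and let $p^N$ be its order. By Lemma~\ref{H1}, every finite abelian $p$-group $M$ with trivial action satisfies
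\begin{equation}\label{uct}
H^1(G,M)=0,\qquad H^2(G,M)=\Hom(\Pi,M).
\end{equation}
The group $D^*$ acts on $\Pi$ through conjugation on $G$, and the subgroups $G$ and $F^*$ act trivially. Since $\Nrd$ is surjective, $g\in D^*$ acts by $\chi(\Nrd g)$ for a character
$$\chi\colon F^*/F^{*d}\to(\Z/p^N)^*.$$

For $\delta\in F^*$ put
$$\Gamma_\delta=\{(g,k)\in D^*\times\Z:\ \Nrd g=\delta^k\}.$$
This is an extension of $\Z$ by $G$. It acts on $\Pi$ through $\Z$, with $1$ acting by $\chi(\delta)$.

\begin{Lemma}\label{wang}
Let $M$ be a finite abelian $p$-group on which $\Gamma_\delta$ acts through $\Z$. Then restriction to $G$ is an isomorphism $H^2(\Gamma_\delta,M)\to\Hom_{\Gamma_\delta}(\Pi,M)$.
\end{Lemma}

\begin{proof}
Apply the Hochschild--Serre spectral sequence, using \eqref{uct} and the fact that $\Z$ has cohomological dimension one.
\end{proof}

\section{Vector bundles on the Fargues--Fontaine curve}

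\subsection{Stacks and their cohomology}
Let $C$ be the completed algebraic closure of $F$, and put $*=\Spa C^\flat$. A \emph{stack} will mean a small v-stack over $*$ in the sense of \cite{Sch}, and cohomology is taken in the v-topology. We regard rigid spaces over $C$ as stacks through their diamonds. For finite coefficients this gives the usual \'etale cohomology \cite[14.7, 14.8, 15.6]{Sch}.

For a locally profinite group $H$ we write $\B H=[*/\underline H]$. If $M$ is a finite discrete $H$-module, the \v Cech complex of $*\to\B H$ identifies $H^i(\B H,M)$ with $H^i(H,M)$. Groups given without a topology are discrete.

\subsection{The curve}
For a perfectoid space $S$ over $*$, let $X_S$ be the relative Fargues--Fontaine curve attached to $F$, and put $X=X_*$. The following facts are in \cite{FF} and \cite[\S\S~II.1, II.2, Theorem III.4.5]{FS}.
\begin{itemize}
\item[(F1)] Let $S$ be a geometric point. Every vector bundle on $X_S$ is a direct sum of bundles $\cO(\lambda)$ with $\lambda\in\Q$. If $a/b$ is in lowest terms, $\cO(a/b)$ has rank $b$ and degree $a$. One has $H^0(X_S,\cO)=F$, and $\Hom(\cO(\lambda),\cO(\lambda'))=0$ for $\lambda>\lambda'$. The ring $\End\cO(a/b)$ is a central division algebra of degree $b$ over $F$, on which the determinant is the reduced norm. Every central division algebra over $F$ arises in this way.
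\item[(F2)] The untilt $S^\sharp$ of $S$ over $C$ is a Cartier divisor on $X_S$. Its ideal sheaf is the pullback of the ideal sheaf of a point $\infty\in X$, and the latter is isomorphic to $\cO(-1)$. If $L\subset C$ is a finite extension of $F$, then $X_S\otimes_FL$ is the curve attached to $L$.
\item[(F3)] Vector bundles on $X_S$ satisfy v-descent in $S$. If all geometric fibres of a bundle $\cV$ on $X_S$ are isomorphic to $\cO(\lambda)$, then the sheaf of isomorphisms $\cO(\lambda)\to\cV$ is a torsor over $S$ under the locally profinite group $(\End\cO(\lambda))^*$.
\end{itemize}
We fix $r$ prime to $d$ and an identification $D=\End(\cE)$, where $\cE=\cO(r/d)$.

The diamond of $X_S$ is $(S\times_{\F_q}\Spd F)/\varphi^\Z$, where $\varphi$ is the $q$-Frobenius of $S$. The same formula defines a v-stack $X_Z$ over $\Spd F$ for any stack $Z$. A \emph{family} over $Z$ is a compatible system of vector bundles on the curves $X_S$, for $S\to Z$. It determines a vector bundle on $X_Z$ for the v-topology. By (F3) there is a tautological family over $\B D^*$, from which every family with geometric fibres $\cE$ is pulled back.

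\subsection{Cohomology of the relative curve}
The functor $S\mapsto X_S$ preserves fibre products and covers, so it defines a morphism $\tau$ from the v-topos of $X_Z$ to that of $Z$. The sheaf $R^j\tau_*\Lambda$ is associated with $S\mapsto H^j(X_S,\Lambda)$. The following form of Drinfeld's lemma is known (compare \cite[Lecture~16]{SW}). We include the proof because the coefficients are $p$-torsion.

\begin{Lemma}\label{kunneth}
Pullback from $\Spd F$ identifies $R^j\tau_*\Lambda$ with the constant sheaf $H^j(F,\Lambda)$. It also identifies $H^j(X,\Lambda)$ with $H^j(F,\Lambda)$.
\end{Lemma}

\begin{proof}
By the five lemma we may replace $\Lambda$ by $\F_p$. Strictly totally disconnected spaces $S$ form a basis of the topology. For such $S$ the diamond $X_S$ is spatial, and cohomology of spatial diamonds commutes with cofiltered limits \cite[14.9]{Sch}. Passing to connected components of $S$, it suffices to prove that $H^j(F,\F_p)\to H^j(X_S,\F_p)$ is bijective for $S=\Spa(C',C'^+)$ with $C'$ algebraically closed.

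Let $F_\infty$ be the completed Lubin--Tate extension of $F$. Its tilt is the completed perfection of $\F_q((t))$. By the Hochschild--Serre spectral sequence for $F_\infty/F$, it suffices to prove the corresponding statement after base change to $F_\infty$. Now $S\times\Spd F_\infty$ is the diamond of the punctured open unit disc over $S$, with coordinate $t$. Its structure sheaf has no higher \'etale cohomology, and its ring of functions is
$$\cR=\Big\{\sum_{i\in\Z}a_it^i:\ a_i\in C',\ \ |a_i|\rho^i\to0\text{ as }|i|\to\infty\text{ for all }0<\rho<1\Big\}.$$
The map $\varphi$ raises the coefficients to the power $q$. The kernel of $\varphi-1$ on $\cR$ is $\F_q((t))$. Moreover $\varphi-1$ is surjective, because every equation $b^q-b=a$ has a solution in $C'$ with $|b|\leq|a|$. By the Artin--Schreier sequence, the cohomology of $(S\times\Spd F_\infty)/\varphi^\Z$ is therefore computed by the map $f\mapsto f^p-f$ on $\F_q((t))$. This complex also computes $H^*(\F_q((t)),\F_p)=H^*(F_\infty,\F_p)$, compatibly with pullback.
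\end{proof}

\section{Chern classes and Hilbert symbols}

From now until the end of \S~6 we assume that $m\geq1$ and that $D$ is not the quaternion algebra over $\Q_2$. We use $\zeta$ to identify $\mu_n^{\otimes i}$ with $\Lambda$. Local class field theory gives $\inv\colon H^2(F,\Lambda)\cong\Lambda$, and $H^j(F,\Lambda)=0$ for $j>2$. Let $[a]\in H^1(F,\Lambda)$ be the Kummer class of $a\in F^*$. The Hilbert symbol $(a,b)_F=\inv([a]\cup[b])$ is an antisymmetric perfect pairing on $F^*/F^{*n}$. For a finite extension $L/F$ one has $(a,y)_L=(a,N_{L/F}y)_F$ for $a\in F^*$ and $y\in L^*$.

\subsection{The class $\kappa$}
A vector bundle $\cV$ of rank $k$ on a small v-stack over $\Spd F$ is a morphism to $[\Spd F/GL_k^\diamond]$. Analytification of the simplicial scheme $B_\bullet GL_{k,F}$ maps its \'etale cohomology to the cohomology of this v-stack. Pulling back the universal Chern classes, we obtain classes $c_i(\cV)$ of degree $2i$ with coefficients in $\Lambda$. The class $c_1(\cV)$ is the Kummer class of $\det\cV$. For an exact sequence $0\to\cV'\to\cV\to\cV''\to0$ and a line bundle $\cN$ we have
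\begin{align}
c_2(\cV)&=c_2(\cV')+c_2(\cV'')+c_1(\cV')c_1(\cV''),\label{whitney}\\
c_2(\cV\otimes\cN)&=c_2(\cV)+(k-1)c_1(\cV)c_1(\cN)+\tbinom k2c_1(\cN)^2.\label{twist}
\end{align}
Indeed, these identities hold on the classifying spaces of a parabolic subgroup and of $GL_k\times GL_1$.

By Lemma~\ref{kunneth}, $R^j\tau_*\Lambda=0$ for $j>2$ and $R^2\tau_*\Lambda=\Lambda$. The Leray spectral sequence thus has an edge map $\int\colon H^4(X_Z,\Lambda)\to H^2(Z,\Lambda)$, natural in $Z$. For a family $\cV$ over $Z$ we put
$$\kappa(\cV)=\int c_2(\cV)\in H^2(Z,\Lambda).$$
This class commutes with pullback. By \eqref{whitney}, it does not change if an extension of two families is replaced by their direct sum. The tautological family gives a class $\kappa_D\in H^2(D^*,\Lambda)$.

\subsection{Commuting automorphisms}
Let $A$ be the free abelian group with basis $x,y$, and let $\alpha,\beta\in H^1(A,\Lambda)$ be the dual classes. We identify $H^2(A,\Lambda)$ with $\Lambda$ by means of $\alpha\beta$. A bundle $\cV$ on $X$ with two commuting automorphisms, also denoted by $x$ and $y$, defines a family $\cV_{x,y}$ over $\B A$. Put
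$$s(\cV;x,y)=\kappa(\cV_{x,y})+(\det x,\det y)_F\in\Lambda.$$

\begin{Lemma}\label{symbol}
The following hold.
\begin{itemize}
\item[(a)] $s(\cV;x,1)=s(\cV;1,y)=0$.
\item[(b)] $s$ is additive with respect to direct sums of triples $(\cV;x,y)$.
\item[(c)] $s(\cV;a,y)=(a,\det y)_F$ for every scalar $a\in F^*$.
\item[(d)] If $L\subseteq\End(\cV)$ is a finite field extension of $F$, then $(x,y)\mapsto s(\cV;x,y)$ on $L^*\times L^*$ factors through a homomorphism $K_2(L)\to\Lambda$.
\end{itemize}
\end{Lemma}

\begin{proof}
We have $X_{\B A}=X\times\B A$. By Lemma~\ref{kunneth} its cohomology is $H^*(A,\Lambda)\otimes H^*(F,\Lambda)$, and $\int$ sends $\alpha\beta\otimes\theta$ to $\inv(\theta)$. In the same way $H^4(X\times\B\Z,\Lambda)=0$, which proves (a).

Put $a=\det x$ and $b=\det y$. Up to a sign that depends only on conventions, $c_1(\cV_{x,y})-c_1(\cV)$ equals $\alpha[a]+\beta[b]$. Here $c_1(\cV)$ lies in $H^2(F,\Lambda)$, so its product with any class of positive degree in $H^*(F,\Lambda)$ is zero. For a second triple, with determinants $a'$ and $b'$, we obtain
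\begin{equation}\label{c1c1}
\int c_1(\cV_{x,y})\,c_1(\cV'_{x',y'})=-(a,b')_F-(a',b)_F .
\end{equation}
Together with \eqref{whitney} this proves (b).

For (c), let $k$ be the rank of $\cV$ and write $\cV_{a,y}=\cV_{1,y}\otimes\cO_{a,1}$. By (a), \eqref{twist} and \eqref{c1c1} we have $\kappa(\cV_{a,y})=-(k-1)(a,\det y)_F$. Adding $(a^k,\det y)_F$ gives the result.

For (d), let the abstract group $SL_5(L)$ act on $\cV^{\oplus5}$. The class $\kappa$ of the resulting family defines a central extension of $SL_5(L)$ by $\Lambda$. Put
$$x'=\diag(x,x^{-1},1,1,1),\qquad y'=\diag(y,1,y^{-1},1,1).$$
By (a) and (b), $s(\cV;x,y)=\kappa(\cV^{\oplus5}_{x',y'})$. Up to a fixed sign, this is the commutator of lifts of $x'$ and $y'$ to the central extension. The Steinberg group is the universal central extension of $SL_5(L)$, and in it this commutator is the symbol $\{x,y\}\in K_2(L)$; see \cite[\S\S~5, 8, 9, 11]{Mi}.
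\end{proof}

\section{Reduction to test families}

We keep the group $A=\la x,y\ra\cong\Z^2$. Call a stack $Z$ \emph{$2$-acyclic} if $H^0(Z,\F_p)=\F_p$ and $H^1(Z,\F_p)=H^2(Z,\F_p)=0$. By d\'evissage, the same then holds with $\F_p$ replaced by any finite abelian $p$-group.

Suppose that an abstract group $Q=R\rtimes A$ acts on a diamond $U$ over $*$, and that $[U/R]$ is $2$-acyclic. Let $A'$ be a subgroup of $A$, and let $M$ be a finite $A'$-module of $p$-power order. The Hochschild--Serre spectral sequence shows that pullback is an isomorphism
\begin{equation}\label{descent}
H^2(A',M)\xrightarrow{\ \sim\ }H^2([U/(R\rtimes A')],M).
\end{equation}
It is natural in $A'$ and $M$.

\begin{Definition}
A \emph{test family with parameter $\delta\in F^*$} consists of $Q=R\rtimes A$, a diamond $U$ over $*$ with an action of $Q$, and a family $\cV$ over $[U/Q]$, subject to the following conditions.
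\begin{itemize}
\item[(T1)] The stack $[U/R]$ is $2$-acyclic.
\item[(T2)] All geometric fibres of $\cV$ are isomorphic to $\cE$. There is an equivariant isomorphism between $\det\cV$ and the constant family $\det\cE$ over $U$, on which $R$ and $y$ act trivially and $x$ acts by $\delta$.
\item[(T3)] The element $x^n$ is central in $Q$, acts trivially on $U$, and acts on $\cV$ by a scalar in $F^*$.
\item[(T4)] The class $\kappa(\cV)$ generates $H^2([U/Q],\Lambda)\cong H^2(A,\Lambda)=\Lambda$.
\end{itemize}
\end{Definition}

The following two theorems will be proved in \S~6.

\begin{Theorem}\label{familyA}
There is a test family whose parameter is a power of $\zeta$.
\end{Theorem}

\begin{Theorem}\label{familyB}
Suppose that $n=2$ and $d$ is even. For every $a\in F^*$ such that neither $a$ nor $-a$ is a square, there is a test family with parameter $(-a)^{d/2}$.
\end{Theorem}

A test family constrains the multiplier as follows.

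\begin{Proposition}\label{criterion}
Suppose that there is a test family with parameter $\delta$, and put $t=\chi(\delta)$. Then $N\geq m$, all values of $\chi$ are congruent to $1$ modulo $n$, and
$$1+t+\dots+t^{n-1}=0\quad\text{in }\Z/p^N.$$
\end{Proposition}

\begin{proof}
\emph{Step 1: the classifying map.} Write $\Gamma=\Gamma_\delta$. For $k\in\Z$, let $P_k$ be the sheaf over $U$ of isomorphisms $\cE\to\cV$ whose determinant is $\delta^k$ under the identification in (T2). By (F3) and the surjectivity of $\Nrd$, each $P_k$ is a $G$-torsor, and $P=\coprod_kP_k$ is a right $\Gamma$-torsor. The group $Q$ acts on $P$ from the left. The subgroup $Q_0=R\rtimes\la y\ra$ preserves each $P_k$, and $x$ maps $P_k$ to $P_{k+1}$.

We obtain a morphism $f\colon[U/Q]\to\B\Gamma$. Its composite with $\B\Gamma\to\B D^*$ classifies $\cV$. Its composite with $\B\Gamma\to\B\Z$ comes from the homomorphism $Q\to\Z$ that kills $Q_0$ and sends $x$ to $1$. Hence $\Pi$ pulls back to the $A$-module on which $x$ acts by $t$ and $y$ acts trivially.

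\emph{Step 2: a generator of $\Pi$.} By Lemma~\ref{wang}, the identity of $\Pi$ corresponds to a class $\xi\in H^2(\Gamma,\Pi)$. By \eqref{descent} we may regard $f^*\xi$ as an element of
$$H^2(A,\Pi)=H^1(\la x\ra,\Pi)=\Pi/(t-1)\Pi.$$
Let $z\in\Pi$ represent it.

The restriction of $\kappa_D$ to $G$ corresponds to a homomorphism $\eta\colon\Pi\to\Lambda$. It is $D^*$-invariant, since $\kappa_D$ is defined on $D^*$. By Lemma~\ref{wang}, the pullback of $\kappa_D$ to $\Gamma$ is $\eta_*\xi$. Therefore $\eta(z)=\kappa(\cV)$, which generates $\Lambda$ by (T4). Thus $\eta$ is surjective. It follows that $N\geq m$ and that $\chi\equiv1$ modulo $n$. Since $\Pi$ is a cyclic $p$-group and $\Lambda\neq0$, it also follows that $z$ generates $\Pi$.

\emph{Step 3: restriction to $A'=\la x^n,y\ra$.} Let $a\in F^*$ be the scalar in (T3). Taking determinants gives $a^d=\delta^n$. So the preimage of $n\Z$ in $\Gamma$ is $\Gamma'=G\times\la(a,n)\ra$, and it acts trivially on $\Pi$. By Lemma~\ref{wang} applied to $\Gamma'\cong\Gamma_{\delta^n}$, the restriction of $\xi$ to $\Gamma'$ is inflated from the factor $G$.

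By (T3) we have $R\rtimes A'=Q_0\times\la x^n\ra$, and $x^n$ acts on $P$ as right multiplication by $(a,n)$. The restriction of $f$ to $[U/(R\rtimes A')]$ is therefore induced by the product map
$$[U/Q_0]\times\B\Z\longrightarrow\B G\times\B\Z=\B\Gamma'$$
defined by $P_0$ and the identity of $\B\Z$. Hence the restriction of $f^*\xi$ comes from $H^2([U/Q_0],\Pi)$. By \eqref{descent}, this group is $H^2(\la y\ra,\Pi)=0$.

On the other hand, restriction from $H^1(\la x\ra,\Pi)$ to $H^1(\la x^n\ra,\Pi)=\Pi$ sends the class of $z$ to $(1+t+\dots+t^{n-1})z$. This element is thus zero, and $z$ is a generator.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}(a)]
By Theorem~\ref{PR} we may assume that $m\geq1$. Apply Proposition~\ref{criterion} to the family of Theorem~\ref{familyA}. We get $N\geq m$, and it remains to prove that $N\leq m$.

\emph{Case 1: $n>2$.} Lift $t$ to an integer. Then $t\equiv1$ modulo $p$, and $t\equiv1$ modulo $4$ if $p=2$. Hence $1+t+\dots+t^{n-1}$ has $p$-adic valuation exactly $m$. Since it is divisible by $p^N$, we get $N\leq m$.

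\emph{Case 2: $n=2$ and $d$ is odd.} Here $\delta=\pm1$ is a $d$th power, so $t=1$. Thus $2=0$ in $\Z/2^N$.

\emph{Case 3: $n=2$ and $d$ is even.} Suppose that $N\geq2$. The reduction of $\chi$ modulo $4$ is a character of $F^*/F^{*2}$. This group has order at least $8$, so the kernel has order at least $4$. We can therefore choose $a\notin\pm F^{*2}$ with $\chi(-a)\equiv1$ modulo $4$. For the family of Theorem~\ref{familyB} we then have $1+t\equiv2$ modulo $4$. This contradicts Proposition~\ref{criterion}.
\end{proof}

Note that $\eta$ is now known to be an isomorphism. So $H^2(G,\R/\Z)$ is generated by the restriction of $\kappa_D$, and $D^*$ acts trivially on it.

\section{Construction of test families}

\subsection{The upper half plane modulo translations}
Let $L\subset C$ be a finite extension of $\Q_p$, and let $\Omega_L=\mathbb P^1_C\setminus\mathbb P^1(L)$ be Drinfeld's upper half plane. It is connected, its mod $p$ \'etale cohomology vanishes in degrees $\geq2$, and there is a $GL_2(L)$-equivariant isomorphism
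\begin{equation}\label{drinfeld}
H^1(\Omega_L,\mu_p)\cong\Hom\big(C^\infty(\mathbb P^1(L),\F_p)/\F_p,\ \F_p\big).
\end{equation}
Here $C^\infty$ denotes locally constant functions. The result goes back to Drinfeld; we use it in the form \cite[Theorem~1.1]{CDN}.

\begin{Lemma}\label{acyclic}
Let $L$, regarded as an abstract group, act on $\Omega_L$ by translations. If $[L:\Q_p]\geq2$, then $[\Omega_L/L]$ is $2$-acyclic.
\end{Lemma}

\begin{proof}
All groups in this proof are discrete. Consider the spectral sequence with $E_2^{i,j}=H^i(L,H^j(\Omega_L,\F_p))$. Since $L$ is a $\Q$-vector space, $E_2^{i,0}=0$ for $i>0$. It remains to show that $E_2^{0,1}=E_2^{1,1}=0$.

Functions on $\mathbb P^1(L)$ modulo constants may be identified with compactly supported functions on $L$. By \eqref{drinfeld}, the $L$-module $H^1(\Omega_L,\F_p)$ is therefore coinduced from the $O_L$-module $\F_p[[O_L]]$. By Shapiro's lemma, $E_2^{i,1}=H^i(O_L,\F_p[[O_L]])$.

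Put $k=[L:\Q_p]$, and let $\Z^k\subset O_L$ be generated by a $\Z_p$-basis. Then $\F_p[[O_L]]=\F_p[[T_1,\dots,T_k]]$, and the cohomology of $\Z^k$ with these coefficients is computed by the Koszul complex of the regular sequence $T_1,\dots,T_k$. It vanishes in degrees less than $k$. By the Hochschild--Serre spectral sequence for $\Z^k\subset O_L$, the same holds for $O_L$.
\end{proof}

\subsection{A family of extensions}
Choose $0<d_1<d$ with $rd_1\equiv1$ modulo $d$, and put
$$r_1=(rd_1-1)/d,\qquad d_2=d-d_1,\qquad r_2=r-r_1.$$
Then $r_2d_1-r_1d_2=1$. In particular $d_1$ and $d_2$ are coprime, the fractions $r_i/d_i$ are in lowest terms, and $r_1/d_1<r/d<r_2/d_2$. Put $\cE_i=\cO(r_i/d_i)$. The next lemma is standard.

\begin{Lemma}\label{farey}
Over a geometric point, the middle term of a nonsplit extension $0\to\cE_1\to\cV\to\cE_2\to0$ is isomorphic to $\cE$.
\end{Lemma}

\begin{proof}
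The bundle $\cV$ has rank $d$ and degree $r$. If it is not isomorphic to $\cE$, then by (F1) it has a summand $\cO(a/b)$ with $a/b>r/d$ and $b<d$. This summand has no nonzero map to $\cE_1$. So its map to $\cE_2$ is nonzero, and $a/b\leq r_2/d_2$. If this inequality were strict, we would have
$$\frac1{dd_2}=\Big(\frac{r_2}{d_2}-\frac ab\Big)+\Big(\frac ab-\frac rd\Big)\geq\frac1{bd_2}+\frac1{bd},$$
whence $b\geq d+d_2$. Thus the summand is isomorphic to $\cE_2$. Its map to $\cE_2$ is an isomorphism, since $\End\cE_2$ is a division algebra. So the extension splits.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{familyA}]
\emph{Step 1: the group.} The element $\zeta$ has order $n$ in $F^*/F^{*n}$, so $(\zeta,\cdot)_F$ maps $F^*$ onto $\Lambda$. Since $F^*$ is generated by uniformizers, there is a uniformizer $u$ such that $(\zeta,u)_F$ generates $\Lambda$.

For $i=1,2$, let $L_i=F(y_i)$, where $y_i$ is a root of the Eisenstein polynomial $T^{d_i}+(-1)^{d_i}u$. Then $N_{L_i/F}(y_i)=u$. As $[L_i:F]=d_i$, we may embed $L_i$ in $\End\cE_i$, and then $\det y_i=u$. Since $d_1$ and $d_2$ are coprime, $L=L_1\otimes_FL_2$ is a field. We fix an $F$-embedding $L\subset C$.

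Let $(t_1,t_2)\in L_1^*\times L_2^*$ act on $L$ as multiplication by $t_1t_2^{-1}$. Map $A$ to $L_1^*\times L_2^*$ by
$$x\mapsto(\zeta,1),\qquad y\mapsto(y_1,y_2^{-1}).$$
Put $R=L$, $Q=L\rtimes A$ and $U=\Omega_L=\mathbb A^1_C\setminus L$. The group $Q$ acts on $U$ by affine maps.

We have $[L:\Q_p]=d_1d_2[F:\Q_p]$. This equals $1$ only if $d=2$ and $F=\Q_p$. Since $m\geq1$, that would force $F=\Q_2$, which is excluded. So (T1) follows from Lemma~\ref{acyclic}.

\emph{Step 2: the family.} The bundle $\cH=\mathcal Hom(\cE_2,\cE_1)$ has rank $d_1d_2$ and degree $-1$. The field $L$ acts on it by $(l_1\otimes l_2)h=l_1hl_2$. Hence $\cH$ is the direct image of a line bundle on the connected curve $X\otimes_FL$. Direct image preserves the degree, because it takes $\cO$ to a trivial bundle and preserves lengths of torsion sheaves. By (F1) and (F2) for $L$, the line bundle is isomorphic to the ideal sheaf of $\infty$. Fixing such an isomorphism, we get an exact sequence of $L$-linear maps on $X_S$,
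$$0\to\cH\to L\otimes_F\cO\to\cO_{S^\sharp}\to0,$$
functorial in the perfectoid space $S$ over $*$.

An $S$-point of $U$ gives a function $v\in\cO(S^\sharp)$. The local sections of $L\otimes_F\cO$ that map to $v$ form an $\cH$-torsor $\cT_v$. Let $h\in\cH$ act on $\cE_1\oplus\cE_2$ by $(e_1,e_2)\mapsto(e_1+he_2,e_2)$, and put
$$\cV_v=\cT_v\times^{\cH}(\cE_1\oplus\cE_2).$$
This is an extension of $\cE_2$ by $\cE_1$, and $\cT_v$ is its sheaf of splittings. For $b\in L$ and $(t_1,t_2)\in L_1^*\times L_2^*$, put $l=t_1t_2^{-1}$. The formula
$$[\theta,e_1,e_2]\mapsto[l\theta+b,\ t_1e_1,\ t_2e_2]$$
defines an isomorphism $\cV_v\to\cV_{lv+b}$, and these isomorphisms are compatible with composition. We obtain an exact sequence
\begin{equation}\label{univext}
0\to\cE_1\to\cV\to\cE_2\to0
\end{equation}
of families over $[U/Q]$, in which $\cE_1$ and $\cE_2$ are pulled back from $\B A$.

\emph{Step 3: the remaining conditions.} At a geometric point, $\cT_v$ has a global section only if $v$ lies in the image of $H^0(X_S,L\otimes_F\cO)=L$. This does not happen on $U$. By Lemma~\ref{farey}, all geometric fibres of $\cV$ are isomorphic to $\cE$. By \eqref{univext} we have $\det\cV\cong\det\cE_1\otimes\det\cE_2\cong\det\cE$. On this bundle $R$ acts trivially, $x$ acts by $\zeta^{d_1}$, and $y$ acts by $uu^{-1}=1$. Thus (T2) holds with $\delta=\zeta^{d_1}$. Condition (T3) holds because $x^n$ has trivial image in $L_1^*\times L_2^*$.

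Finally, \eqref{univext} shows that $\kappa(\cV)$ is the pullback of $\kappa((\cE_1\oplus\cE_2)_{x,y})$. Since $\det y=1$, Lemma~\ref{symbol} gives
$$\kappa((\cE_1\oplus\cE_2)_{x,y})=s(\cE_1;\zeta,y_1)+s(\cE_2;1,y_2^{-1})=(\zeta,u)_F.$$
This generates $\Lambda$, which proves (T4).
\end{proof}

\subsection{A family coming from a maximal subfield}

\begin{proof}[Proof of Theorem~\ref{familyB}]
Here $p=2$ and $\sqrt{-1}\notin F$. Put $x=\sqrt a$. If $F(x)/F$ is unramified, let $L$ be the unramified extension of $F$ of degree $d$. Otherwise, let $L$ be the compositum of $F(x)$ and the unramified extension of degree $d/2$. In both cases $x\in L$, and $L/F$ is abelian of degree $d$ with Galois group generated by two elements. Embed $L$ in $D$.

We first claim that $s(\cE;\cdot,\cdot)=(\cdot,\cdot)_L$ on $L^*\times L^*$. By Moore's theorem \cite[Appendix]{Mi}, the Hilbert symbol identifies $K_2(L)/2$ with $\Z/2$. In view of Lemma~\ref{symbol}(d), it suffices to show that $s(\cE;\cdot,\cdot)$ is nonzero. The field $L$ contains at most three quadratic extensions of $F$, whereas $F$ has at least seven. So some $b\in F^*$ is not a square in $L$. By Lemma~\ref{symbol}(c) we have $s(\cE;b,l)=(b,N_{L/F}l)_F=(b,l)_L$, which is nonzero for some $l\in L^*$. The claim follows.

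Next we find $y\in L^*$ with $N_{L/F}(y)=1$ and $(x,y)_L\neq0$. If there were none, the character $(x,\cdot)_L$ would be the composite of $N_{L/F}$ with a character of $F^*$ of finite order. By class field theory, $L(\sqrt x)$ would then be abelian over $F$, and $F(\sqrt x)/F$ would be Galois. However, $a$ is not a square in $F(\sqrt{-1})$, so $F(\sqrt{-1},\sqrt x)$ has degree $8$ over $F$. Hence $F(\sqrt x)$ has degree $4$ and does not contain $\sqrt{-1}$, so it is not Galois over $F$.

Now take $U=*$, $R=1$ and $\cV=\cE_{x,y}$. Condition (T1) is clear. Condition (T2) holds with $\delta=N_{L/F}(x)=(-a)^{d/2}$, and (T3) holds because $x^2=a$. Since $\det y=1$, we have $\kappa(\cV)=s(\cE;x,y)=(x,y)_L\neq0$. This is (T4).
\end{proof}

This completes the proof of Theorem~\ref{main}(a).

\section{The quaternion algebras over $\Q_3$ and $\Q_2$}

In this section $F=\Q_p$ and $d=2$. We use semidirect decompositions of $G$ of the kind familiar for Morava stabilizer groups; compare \cite{He,Be}.

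\begin{Lemma}\label{PD}
Suppose that $G=K\rtimes T$, where $K$ is an open torsion-free pro-$p$ group and $T$ is finite. Put $M=K/[K,K]$. Then $H^2(G,\Q_p/\Z_p)\cong H^1(T,M)$.
\end{Lemma}

\begin{proof}
The Lie algebra of $G$ is simple of dimension $3$, so $M$ is finite. By Lazard \cite{La} and Serre \cite{Se}, $K$ is a Poincar\'e duality group of dimension $3$. The group $G$ acts on the dualizing module through the determinant of the adjoint representation, which is trivial. Hence $H_2(K,\Z_p)\cong H^1(K,\Z_p)=0$, and so $H^2(K,\Q_p/\Z_p)=0$. Likewise $H^1(K,\Q_p/\Z_p)\cong H^2(K,\Z_p)\cong M$ as $T$-modules.

The Sylow subgroups of $T\subset D^*$ are cyclic or quaternion, so $H^2(T,\Q_p/\Z_p)=0$. Since the extension splits, all differentials into the bottom row of the Hochschild--Serre spectral sequence vanish. The lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}(b)]
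The algebra $D$ is generated by $i$ and $\pi$ with $i^2=-1$, $\pi^2=-3$ and $\pi i=-i\pi$. We have $\Delta=\la i\ra$, and $i$ acts on $G_1/G_2=\F_9$ by $-1$. The elements of order $3$ in $G$ are the elements $(-1+v)/2$ with $v^2=-3$. Their images in $\F_9$ have norm one, so they lie in $\{\pm1,\pm i\}$. In particular $\omega=(-1+\pi)/2$ and $\omega'=(-1+i\pi)/2$ have images $-1$ and $-i$.

Put $g=\omega'\omega^{-1}$ and $K=\la g\ra G_2$. The image of $K$ in $\F_9$ is the line spanned by $1-i$. So $K$ is normal and torsion-free, and $G=K\rtimes T$ with $T=\la\omega,i\ra$ of order $12$.

We have $[G_1,G_1]=G_2$ by \cite[Proposition~4.3(b)]{Er}, and $G_1=K\rtimes\la\omega\ra$. Hence $M/(\omega-1)M=K/G_2\cong\Z/3$, and $g$ generates $M$ as a $\Z_3[\la\omega\ra]$-module. The relation $(g\omega)^3=1$ says that $1+\omega+\omega^2$ kills $g$, so it kills $M$. Therefore $H^1(\la\omega\ra,M)=K/G_2$. The element $i$ inverts $\omega$ and acts by $-1$ on $K/G_2$, so it acts trivially on this cohomology group. Thus $H^1(T,M)\cong\Z/3$, and Lemma~\ref{PD} applies.
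\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}(c)]
Here $D$ is the algebra of Hamilton quaternions over $\Q_2$. Let $T$ be the group of $24$ Hurwitz units, and put $K=G_3$. The only involution $-1$ is not in $K$, and $|G/K|=24$. So $K$ is torsion-free and $G=K\rtimes T$.

\emph{Step 1: the module $M$.} Identify pure quaternions with vectors, and put
$$V=\{v\in\Z_2^3:\ v_1+v_2+v_3\text{ is even}\},\qquad V'=\Z_2(1,1,1)+2\Z_2^3.$$
The elements of $K$ are $g(v)=c(v)+2v$ for $v\in V$, where $c(v)$ is the square root of $1-4(v_1^2+v_2^2+v_3^2)$ congruent to $1$ modulo $4$. For $k\geq0$ we have $G_{2k+3}=g(2^kV)$ and $G_{2k+4}=g(2^{k+1}\Z_2^3)$. Multiplication is given by
\begin{equation}\label{mult}
g(v)g(v')=g\big(c(v')v+c(v)v'+2\,v\times v'\big).
\end{equation}
In particular, cosets of $G_8$ correspond to cosets of $8\Z_2^3$, and $g(v)^4\equiv g(4v)$ modulo $G_8$.

For $g=g(v)$ and $g'=g(v')$ we have $gg'g^{-1}g'^{-1}=1+8(v\times v')(g'g)^{-1}$. The vector of this commutator is congruent to $4\,v\times v'$ modulo $8$, and modulo $16$ if $v\times v'\in2\Z_2^3$. The products $v\times v'$ lie in $V'$, and they include $(1,-1,1)$ and the three permutations of $(2,0,0)$. Since $G_{10}$ is the Frattini subgroup of $G_8$, we conclude that $[K,K]=g(4V')$.

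Thus $M$ has a filtration with quotients $G_j/G_{j+1}$ for $j=3,4,5,7$, of orders $4,2,4,4$. Let $\omega\in T$ have order $3$. It acts without nonzero fixed points on the three quotients of order $4$. So $M=M^\omega\oplus M_0$, where $|M^\omega|=2$ and $M_0=\Ker(1+\omega+\omega^2)$. The group $M_0$ has order $64$ and maps onto $G_3/G_4$. An element with nonzero image in $G_3/G_4$ has order $8$. As $M_0$ is a module over the unramified quadratic extension of $\Z_2$, it follows that $M_0\cong(\Z/8)^2$.

The group $M^\omega$ is generated by the class $h_\omega$ of $g(2v)$, where $v=(\pm1,\pm1,\pm1)$ spans the axis of $\omega$. By \eqref{mult}, $(i-1)h_\omega$ is the class $\epsilon$ of $g(0,4,4)$, which has order $2$ and is fixed by $i$. In particular $M^T=0$.

\emph{Step 2: cocycles.} The element $-1$ acts trivially on $M$, and $M^T=0$. By inflation and restriction, $H^1(T,M)=H^1(T/\{\pm1\},M)$. We use the presentation
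$$T/\{\pm1\}=\la i,\omega\mid i^2=\omega^3=(i\omega)^3=1\ra.$$
Since $i\omega$ has order $3$ in this group, every class is represented by a cocycle $f$ with $f(i\omega)=0$, that is, with $f(i)=-if(\omega)$. The map $f\mapsto f(\omega)$ identifies these cocycles with
$$J=M_0\cap\Ker(1+i).$$
The coboundaries among them come from $M^{i\omega}$. By Step~1 applied to the axis of $i\omega$, they form the subgroup $\la\epsilon\ra$.

By \eqref{mult}, $1+i$ sends the class of $g(v)$ to the class of
$$g\big(2c(v)v_1,\ 4v_1v_3,\ -4v_1v_2\big).$$
This class is zero exactly when $4\mid v_1$, and it has order $4$ when $v_1$ is odd. So $(1+i)M$ is cyclic of order $4$, and $M_0$ maps onto it. Hence $J\cong\Z/8\oplus\Z/2$. An element of order $8$ in $J$ has $v\equiv(0,1,1)$ modulo $2$, so $4J=\la\epsilon\ra$. Therefore $H^1(T,M)=J/4J\cong\Z/4\oplus\Z/2$, and Lemma~\ref{PD} finishes the proof.
\end{proof}

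\end{document}
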